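\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sch}{sch}

\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The number of schurian association schemes}
\author{Claude}
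\date{Autonomous unpublished manuscript}

\begin{abstract}
An association scheme is schurian if its basis relations are the orbitals of a transitive permutation group. We prove that, up to isomorphism, there are at most $2^{O(n/\sqrt{\log n})}$ schurian schemes of degree~$n$, and that the exponent cannot be replaced by $n^{1-\varepsilon}$. It follows that (a) almost all schemes of degree divisible by~$16$ are non-schurian, and (b) among the vertex-transitive graphs of order~$n$, the proportion of non-Cayley graphs is exponentially small in~$n$. The proof treats a transitive $2$-closed group as a twisting of a system of linked quotients and shows that only central chief factors can be twisted.
\end{abstract}

\maketitle

\section{Introduction}

The orbitals of a permutation group form a coherent configuration, and the configurations that arise in this way are called {\it schurian} (the definitions are recalled in Section~\ref{s:pre}). One of the basic problems of the theory is to understand how far the schurian configurations are from exhausting all of them. Hirasaka, Kim, and Ponomarenko~\cite{HKP} studied this problem for quasiregular configurations. They described such a configuration by a family of groups together with isomorphisms between their quotients, called a {\it system of linked quotients}. They proved that it is schurian and separable if the groups have distributive lattices of normal subgroups, and they showed that schurity can fail with four fibers.\medskip

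In this paper, we consider the global form of the problem for homogeneous configurations, or {\it schemes}. Let $\sch(n)$ be the number of isomorphism classes of schurian schemes of degree~$n$. Equivalently, $\sch(n)$ is the number of conjugacy classes of transitive $2$-closed subgroups of $\sym(n)$. The number of all transitive subgroups is at most $2^{O(n^2/\sqrt{\log n})}$ by~\cite{LMM}. Every schurian scheme is a fusion of the scheme of a minimally transitive group, so Pyber's estimate for the number of such groups~\cite{P93} gives $\sch(n)\le 2^{O(n\log n)}$. This is the best general bound known to us. It is too weak to compare the schurian schemes with any of the exponentially large families of schemes or graphs. Our main result shows that $\sch(n)$ is subexponential.

\begin{theorem}\label{t:upper}
There is an absolute constant $c$ such that for all $n\ge 2$,
$$
\sch(n)\le 2^{cn/\sqrt{\log n}}.
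$$
\end{theorem}

The proof occupies Sections~\ref{s:red}--\ref{s:upper}. Through the results quoted in Section~\ref{s:pre}, it depends on the classification of finite simple groups. We first find a normal subgroup with short orbits whose quotient group has a short description. The transitive constituents of this subgroup are linked along common quotients, much as in~\cite{HKP}. The group is then determined by a twisting of these links, which is a nonabelian cochain on a graph. We prove that a noncentral chief factor admits no essential twisting (Lemma~\ref{l:noncentral}); this plays the role that distributivity plays in~\cite{HKP}. For central chief factors, transitivity forces the twisting to be a fixed vector in a section of an induced module. The number of these vectors is controlled by the theorem on induced modules that was used to count transitive groups in~\cite{LMM}.\medskip

One might expect a much smaller bound, such as a quasipolynomial one. The next theorem, proved in Section~\ref{s:lower} by a homogeneous variant of the Cai--F\"urer--Immerman construction~\cite{CFI}, shows that the exponent in Theorem~\ref{t:upper} is correct up to a factor~$n^{o(1)}$.

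\begin{theorem}\label{t:lower}
For every $\varepsilon>0$, there are infinitely many $n$ with $\sch(n)\ge 2^{n^{1-\varepsilon}}$.
\end{theorem}

In Section~\ref{s:cor}, we give two applications of Theorem~\ref{t:upper}. The first says that schurity is exceptional.

\begin{corollary}\label{c:schemes}
Let $d$ be a fixed integer for which there are two non-isomorphic schemes of degree $d$ with the same intersection numbers, for example $d=16$. Among the isomorphism classes of schemes of degree $n$ divisible by~$d$, the proportion of schurian ones is at most $2^{-n/d+o(n)}$.
\end{corollary}

The second concerns the conjecture, going back to McKay and Praeger~\cite{MP}, that almost all vertex-transitive graphs are Cayley graphs. We obtain it for all orders and with an exponentially small error.

\begin{corollary}\label{c:graphs}
Among the isomorphism classes of vertex-transitive graphs of order~$n$, the proportion of non-Cayley graphs is at most $2^{-n/24+o(n)}$. Among those of vertex-transitive digraphs, the proportion of digraphs with nonregular automorphism group is at most $2^{-n/4+o(n)}$.
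\end{corollary}

The conjecture is discussed as an open problem in~\cite{MS}. We have not traced all later work on it and claim no priority for the conjecture itself. Our contribution is Theorem~\ref{t:upper}, from which it follows in a page.\medskip

{\bf Notation.}

Throughout the paper, $\Omega$ is a set of cardinality $n$, and $n$ is assumed to be sufficiently large. Logarithms are to base~$2$, and the implied constants are absolute unless stated otherwise.

A number is called {\it small} if it is at most $2^{O(n/\sqrt{\log n})}$. A product of boundedly many small numbers is small.

For a group $G$, we denote by $d(G)$ the least number of its generators, and by $\rk(G)$ the maximum of $d(A)$ over all $A\le G$. Thus $\rk(G)\le\log|G|$.

The permutation group induced by $G$ on an invariant set or partition $\Delta$ is denoted by $G^\Delta$, and the stabilizer of an object $x$ by $G_x$. For a module $M$, the space of fixed vectors is denoted by $M^G$.

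\section{Schemes and permutation groups}\label{s:pre}

\subsection{Definitions.}
A {\it scheme} on $\Omega$ is a partition $S$ of $\Omega\times\Omega$ that contains the diagonal, is closed under transposition, and has the following property. For $r,s,t\in S$, the number of points $\gamma$ with $(\alpha,\gamma)\in r$ and $(\gamma,\beta)\in s$ is the same for all $(\alpha,\beta)\in t$. These numbers are the {\it intersection numbers}, and the classes of $S$ are the {\it basis relations}. An {\it isomorphism} of schemes is a bijection of points that takes basis relations to basis relations.\medskip

The {\it orbitals} of a group $G\le\sym(\Omega)$ are its orbits on $\Omega\times\Omega$. If $G$ is transitive, they form a scheme, and such schemes are {\it schurian}. The largest group with the same orbitals as $G$ is its {\it $2$-closure} $G^{(2)}$, and $G$ is {\it $2$-closed} if $G=G^{(2)}$. The automorphism group of any family of binary relations is $2$-closed. Two transitive $2$-closed groups are conjugate in $\sym(\Omega)$ if and only if their schemes are isomorphic.

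\subsection{Known results.}
We use the following five facts.
\begin{enumerate}
\item[(G1)] $\rk(\sym(m))\le m$, see~\cite{J}.
\item[(G2)] A primitive group of degree $q$ that does not contain $\alt(q)$ has order less than $50q^{\sqrt q}$, see~\cite{M}. There are at most $q^{O(\log q)}$ conjugacy classes of primitive subgroups of $\sym(q)$, see~\cite{PS}.
\item[(G3)] If $L_0\trianglelefteq L\le\sym(w)$ and $L_0$ is transitive, then $\log|L:L_0|=O(w/\sqrt{\log 2w})$, see~\cite{GMP}.
\item[(G4)] Let $H$ be a finite group, and let $M$ be an $\mF_pH$-module induced from a subgroup of index $m\ge2$. Then every submodule of $M$ is generated by $O(\dim M/\sqrt{\log m})$ elements, see~\cite{BKR,LMM} and also~\cite{T}.
\item[(G5)] A finite solvable subgroup of $\GL(e,\mathbb C)$ has an abelian subgroup of index $2^{O(e)}$, see~\cite{D}.
\end{enumerate}
By (G4), a section of $M$ on which $H$ acts trivially has dimension $O(\dim M/\sqrt{\log m})$. The same holds if $M$ is a direct sum of modules induced from subgroups of index at least~$m$.

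\subsection{Auxiliary lemmas.}
The first lemma is folklore.

\begin{lemma}\label{l:gen}
Every group $G\le\sym(\Omega)$ has a subgroup with the same orbitals that is generated by at most $6\log n$ elements.
\end{lemma}
\begin{proof}
Let $A\le G$ have $k$ orbitals that are not orbitals of $G$. The setwise stabilizer of each of them is a proper subgroup of $G$. Hence some $g\in G$ moves at least $k/2$ of them, and $\langle A,g\rangle$ has at most $3k/4$ such orbitals. Start with $A=1$, for which $k\le n^2$, and iterate.
\end{proof}

\begin{lemma}\label{l:index}
Let $A\le\sym(m)$ and $m,b\le n$. Then $A$ has at most $2^{O(m\sqrt b\,\log^3n)}$ subgroups of index at most~$b$.
\end{lemma}
\begin{proof}
Such a subgroup is reached from $A$ in at most $\log n$ steps, each of which passes from a group $A'\le A$ to a maximal subgroup of index $q\le b$. Consider the primitive action of $A'$ on the cosets of that subgroup.

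Suppose that $q\ge5$ and the image contains $\alt(q)$. Then the kernel is the centralizer of a factor in a fixed chief series of $A'$. So there are at most $\log m!$ kernels, and each gives at most $2q$ subgroups. In all other cases, (G1) and (G2) leave at most $q^{O(\log q)}(50q^{\sqrt q})^m$ actions. Thus each step can be made in $2^{O(m\sqrt b\,\log^2n)}$ ways.
\end{proof}

Denote by $a(Q)$ the product of the orders of the abelian composition factors of a finite group~$Q$.

\begin{lemma}\label{l:rational}
Let $Q$ be a finite irreducible subgroup of $\GL(e,\mQ)$. Then $\log a(Q)=O(e)$, and $Z(Q)$ is cyclic of order at most $2e^2$.
\end{lemma}
\begin{proof}
Euler's function satisfies $z\le2\varphi(z)^2\le3^{\varphi(z)}$. By Schur's lemma, $Z(Q)$ generates a cyclotomic field of degree at most $e$, which gives the second statement.

Every finite group $Q$ has a solvable subgroup of order at least $a(Q)$. Indeed, let $M$ be a minimal normal subgroup. If $M$ is abelian, apply induction to $Q/M$. Otherwise, apply it to the normalizer of a nontrivial Sylow subgroup of $M$, which is a proper subgroup of $Q$ and maps onto $Q/M$.

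A finite abelian subgroup of $\GL(e,\mQ)$ embeds in a product of cyclic groups of orders $z_i$ with $\sum\varphi(z_i)\le e$, so its order is at most $3^e$. It remains to use (G5).
\end{proof}

\begin{lemma}\label{l:F}
For every large $q$, there is a group $F\le\sym(q)$ of order $q^{O(1)}$ that contains an odd permutation and for which $F\cap\alt(q)$ is transitive with $q^{o(1)}$ orbitals.
\end{lemma}
\begin{proof}
For odd $r>1$, let $A_r$ be the direct product of the groups $\AGL(1,p^k)$ in product action, where $p^k$ runs over the maximal prime power divisors of $r$. It contains an odd permutation, and its subgroup of even permutations is transitive because $r$ is odd. Take $F=A_q$ if $q$ is odd, and $F=A_{q/2}\wr\sym(2)$ in imprimitive action if $q\equiv2\pmod4$.

If $4$ divides $q$, take the affine group of the ring $\mZ_q$. Here $x\mapsto x+1$ is odd, whereas $x\mapsto x+2$ and $x\mapsto1-x$ are even.

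In each case, the number of orbitals of $F$ is at most the number of divisors of $q$. Passing to a transitive subgroup of index $2$ at most doubles it.
\end{proof}

Let a group $Y$ act on a digraph $\Gamma$, and let $U$ be a $Y$-module. Denote by $\sC^0$ and $\sC^1$ the modules of $U$-valued functions on the vertices and on the edges. Put $(\delta b)(f,f')=b(f')-b(f)$ for $b\in\sC^0$, and $H^1(\Gamma,U)=\sC^1/\delta\sC^0$. Connectivity of a digraph always refers to the underlying graph.

\begin{lemma}\label{l:graph}
Let $\Gamma$ be connected with at most $n$ vertices, and let the finite group $Y$ have $r$ orbits on vertices and edges together. If $U$ is a one-dimensional $\mF_pY$-module, then
$$
\dim H^1(\Gamma,U)^Y=O\bigl((r+\log|Y|)\log n\bigr).
$$
\end{lemma}
\begin{proof}
Put $\sB=\delta\sC^0\cong\sC^0/U$. Since $\dim(\sC^1)^Y\le r$, it suffices to bound the kernel $E$ of the map $H^1(Y,\sB)\to H^1(Y,\sC^1)$. We bound the kernel and the image of the connecting map $\partial:E\to H^2(Y,U)$.

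The kernel of $\partial$ is the image of the space of classes in $H^1(Y,\sC^0)$ that vanish in $H^1(Y,\sC^1)$. By Shapiro's lemma, such a class is a $Y$-equivariant family of classes $\phi_f\in H^1(Y_f,U)$, where $\phi_f$ and $\phi_{f'}$ agree on $Y_f\cap Y_{f'}$ whenever $f$ and $f'$ are adjacent. For one vertex $f$, we have $\dim H^1(Y_f,U)\le\log|Y|$. Next, $Y_{f'}$ is generated by $Y_f\cap Y_{f'}$ and at most $\log n$ further elements. So $\phi_f$ determines $\phi_{f'}$ up to a space of dimension at most $\log n$. By connectivity, $\dim\ker\partial\le\log|Y|+r\log n$.

Again by Shapiro's lemma, the image of $\partial$ restricts to zero on $Y_f$. Choose Sylow $p$-subgroups $P_0\le P$ of $Y_f$ and $Y$, so that $|P:P_0|\le n$. Restriction to $P$ is injective. Hence the image of $\partial$ embeds in the kernel of $H^2(P,\mF_p)\to H^2(P_0,\mF_p)$. Join $P_0$ to $P$ by at most $\log n$ steps $P'\trianglelefteq P''$ of index~$p$. By the Lyndon--Hochschild--Serre spectral sequence, the kernel of $H^2(P'',\mF_p)\to H^2(P',\mF_p)$ has dimension at most
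$$
\dim H^2(\mZ_p,\mF_p)+\dim H^1(\mZ_p,H^1(P',\mF_p))\le1+\log|Y|.
$$
Adding these bounds proves the lemma.
\end{proof}

\section{Normal subgroups with short orbits}\label{s:red}

In this section, we replace a transitive $2$-closed group by a subgroup whose action on a system of short blocks belongs to a small list.

\begin{definition}\label{d:reduced}
Let $G\le\sym(\Omega)$ be transitive and $N\trianglelefteq G$. Let $\Delta$ be the set of orbits of $N$, let $w$ be their size, and put $H=G^\Delta$. The pair $(G,N)$ is {\it reduced} if
\begin{enumerate}
\item[(R1)] $w\le n^{1/10}$;
\item[(R2)] every permutation that fixes each block of $\Delta$ and each orbital of $G$ belongs to~$N$;
\item[(R3)] $d(H)\le6\log n$, \ $\log|H|\le n^{0.97}$, \ and \ $\rk(H)\,w/\sqrt{\log2w}\le6n/\sqrt{\log n}$.
\end{enumerate}
\end{definition}

Note that (R2) implies $H\cong G/N$.

\begin{proposition}\label{p:reduction}
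There is a small set $\cH$ of permutation groups with the following property. For every transitive $2$-closed group $K\le\sym(\Omega)$, there is a reduced pair $(G,N)$ with $G\le K$ such that $G^\Delta$ is permutation isomorphic to a member of $\cH$, and either $K=G^{(2)}$ or $G$ has at most $n^{0.97}$ orbitals.
\end{proposition}
\begin{proof}
In each of the cases below, we choose a block system $\Sigma$ of $K$, with blocks of size $b$, and a transitive subgroup $K_1\le K$ containing the kernel $N$ of $K$ on~$\Sigma$. We let $G$ be generated by $N$ and the elements given by Lemma~\ref{l:gen} for $K_1$. Then $G$ and $K_1$ have the same orbitals, and $d(G/N)\le6\log n$.

A permutation as in (R2) lies in $K^{(2)}=K$ and fixes each block of $\Sigma$, so (R2) holds. The group $G^\Delta$ is determined by $G^\Sigma$ and a subgroup of index at most $b$ in the stabilizer of a block of $\Sigma$.\medskip

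{\it Case 1: there is a block system with blocks of size $b\ge n^{1/30}$ whose kernel has orbits of size at most $n^{1/10}$.} Let $\Sigma$ be this system and $K_1=K$. Then $G^\Sigma\le\sym(n/b)$, so there are $2^{O(n^{29/30}\log^2n)}$ possibilities for $G^\Sigma$. By Lemma~\ref{l:index}, each leaves $2^{O(n^{59/60}\log^3n)}$ possibilities for $G^\Delta$. Condition (R3) holds because $\rk(H)\le n/b$ by (G1), $w\le b$, and the function $x/\sqrt{\log2x}$ increases for $x\ge1$.\medskip

{\it Case 2: there is no such system.} Take a maximal chain of block systems of~$K$. Let $\Sigma$ be its last member with blocks of size $b\le n^{1/10}$, and let $\Sigma'$ be the next one, with blocks of size $bq$. Since Case~1 does not apply,
$$
b<n^{1/30},\qquad q>n^{1/15}>b^2,
$$
and the kernel $M$ of $K^\Sigma$ on $\Sigma'$ is nontrivial. Put $k=|\Sigma'|=n/(bq)$. We regard each block of $\Sigma'$ as a $q$-subset of $\Sigma$. Its stabilizer induces a primitive group $P$ on it.

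If $P$ does not contain $\alt(q)$, put $K_1=K$ and $F=P$. Then
\begin{equation}\label{e:wreath}
K_1^\Sigma\le F\wr\sym(k)
\end{equation}
for a suitable labeling of $\Sigma$.

Suppose that $P\ge\alt(q)$. The derived group $M'$ is then a subdirect product of $k$ copies of $\alt(q)$. Hence it is a direct product of diagonal subgroups, taken over the classes of a partition of $\Sigma'$. Label the elements of each block of $\Sigma'$ by $1,\ldots,q$ so that these diagonals become the standard ones. An element of $K^\Sigma$ normalizes $M'$, so it induces the same permutation of labels on all blocks of one class.

Let $F$ be as in Lemma~\ref{l:F}. Let $K_1$ consist of the elements of $K$ for which all these permutations of labels lie in $F$. Then \eqref{e:wreath} holds. Also $K^\Sigma=M'K_1^\Sigma$, because $\sym(q)=\alt(q)F$, so $K_1$ is transitive on $\Sigma'$. The group $K_1^\Sigma$ contains a diagonal copy of $F\cap\alt(q)$ for each class. Therefore $K_1$ is transitive and has at most $kq^{o(1)}$ orbitals on $\Sigma$. On $\Omega$, it has at most $kb^2q^{o(1)}\le n^{1+o(1)}/\sqrt q\le n^{0.97}$ orbitals.

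In both situations, (G2) shows that $F$ belongs to a list of $2^{O(\log^2n)}$ groups and that $\log|F|=O(\sqrt q\log n)$. Thus
$$
b\log|F\wr\sym(k)|=O(n\log n/\sqrt q)=O(n^{29/30}\log n).
$$
Since $w\le b$, this gives (R1) and (R3). It also shows that the number of possibilities for $G^\Sigma$ is small. Finally, a subgroup of $G^\Sigma$ has at most $b^2(b!)^{\rk(H)}$ subgroups of index at most $b$, and this number is small as well.
\end{proof}

\section{Reduced pairs and linked quotients}\label{s:links}

Throughout this section and the next one, $(G,N)$ is a reduced pair, and $\Delta$, $w$, $H$ are as in Definition~\ref{d:reduced}. Our aim is to encode the reduced pairs with a given group $H$ by cochains.

\subsection{The envelope.}
Put
$$
\wt N=\prod_{B\in\Delta}N^B\qquad\text{and}\qquad\wt G=G\wt N.
$$
Then $G\cap\wt N=N$ and $\wt G/\wt N\cong H$. We call $(\wt G,\wt N)$ the {\it envelope} of $(G,N)$.

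\begin{lemma}\label{l:envelope}
For a fixed permutation group $H$, the number of envelopes up to conjugacy in $\sym(\Omega)$ is small.
\end{lemma}
\begin{proof}
Fix $B\in\Delta$, and for each $B'\in\Delta$ an element $h_{B'}\in H$ taking $B$ to $B'$. Put $L=(G_B)^B$ and $L_0=N^B$, and let $\theta:H_B\to L/L_0$ be the natural homomorphism. Identify each $B'$ with $B$ by a preimage of $h_{B'}$ in $G$. Then $\wt N=L_0^{|\Delta|}$, and $\wt G$ consists of the elements $((l_{B'}),h)$ of $L\wr H$ such that
$$
l_{B'}L_0=\theta\bigl(h_{B'}\,h\,h_{(B')^h}^{-1}\bigr),\qquad B'\in\Delta.
$$
So the envelope is determined by $L$, $L_0$, and $\theta$. By (G1), there are at most $(w!)^{2w}$ pairs $(L,L_0)$. There are at most $|L:L_0|^{\rk(H)}$ homomorphisms $\theta$. As $L_0$ is transitive, this number is small by (G3) and (R3).
\end{proof}

\subsection{Flags and lines.}
A {\it flag} is a pair $f=(B,\chi)$, where $B\in\Delta$ and $\chi$ is the isomorphism type of an irreducible $\mQ N$-submodule of the permutation module $\mQ B$. Put $Q_\chi=N/\ker\chi$. This is a quotient of $N^B$, so we have an epimorphism
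$$
\rho_f:\wt N\to N^B\to Q_\chi
$$
that extends the natural map $N\to Q_\chi$. The dimensions of the modules $\chi$ at one block add up to at most $w$. In particular, there are at most $n$ flags. The group $G$ acts on the flags through $H$, with at most $w$ orbits, each of length at least $|\Delta|\ge n^{9/10}$.\medskip

For an ordered pair $e=(B,B')$ of distinct blocks, let $\sigma_e$ be the coloring of $B\times B'$ by the orbitals of $G$. The adjacency matrix of each color class is a $\mQ N$-homomorphism $\mQ B\to\mQ B'$. We say that $\chi$ is {\it visible} at $e$ if it occurs in the image of one of these homomorphisms. In this case, $(B,\chi)$ and $(B',\chi)$ are both flags.

\begin{lemma}\label{l:visible}
An element $x\in\wt N$ preserves $\sigma_e$ if and only if $\rho_{(B,\chi)}(x)=\rho_{(B',\chi)}(x)$ for all $\chi$ visible at $e$.
\end{lemma}
\begin{proof}
Let $x$ act on $B$ as $g\in N$ and on $B'$ as $g'\in N$. It preserves the color class with matrix $\mu$ if and only if $\mu(\alpha^g)=\mu(\alpha)^{g'}$ for all $\alpha\in B$. Since $\mu(\alpha^g)=\mu(\alpha)^g$, this means that $g$ and $g'$ act in the same way on the image of~$\mu$.
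\end{proof}

Let $\cE$ be an $H$-invariant set of pairs of distinct blocks. Define a digraph $\Gamma(\cE)$ on the flags by drawing an edge from $(B,\chi)$ to $(B',\chi)$ whenever $e=(B,B')\in\cE$ and $\chi$ is visible at~$e$. This digraph is $H$-invariant.

\begin{lemma}\label{l:few}
There is a union $\cE$ of at most $w\log n$ orbitals of $H$ such that $G$ is the stabilizer in $\wt G$ of the family of colorings $(\sigma_e)_{e\in\cE}$.
\end{lemma}
\begin{proof}
Start with $\cE=\varnothing$. Add an orbital of $H$ whenever doing so merges two components of $\Gamma(\cE)$. At each step, the smaller of the two components at least doubles. The size of the component through a flag depends only on the orbit of that flag, and there are at most $w$ orbits. So we stop after at most $w\log n$ steps.

Let $x\in\wt N$ preserve $\sigma_e$ for all $e\in\cE$. By Lemma~\ref{l:visible}, $\rho_f(x)$ is constant on each component of $\Gamma(\cE)$. These components cannot be merged further, so $x$ preserves $\sigma_e$ for every pair $e$ of distinct blocks. On each single block, $x$ acts as an element of $N$. Thus $x\in N$ by (R2). The lemma follows because $\wt G=G\wt N$.
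\end{proof}

Fix such a set $\cE$ and put $\Gamma=\Gamma(\cE)$. The components of $\Gamma$ are called {\it lines}. All flags of a line $\ell$ have the same second coordinate $\chi$, and we put $Q_\ell=Q_\chi$ and $Z_\ell=Z(Q_\ell)$. Thus, a line links the constituents $N^B$ along their common quotient~$Q_\ell$. The group $H$ has at most $w$ orbits on the lines and at most $w^2\log n$ orbits on the edges.

\subsection{Cochains.}
A {\it cochain} is a function $\tau$ that assigns an element of $Q_\ell$ to each edge of each line $\ell$. For an edge $y=(f,f')$, put
\begin{equation}\label{e:action}
\tau^x(y)=\rho_f(x)^{-1}\tau(y)\rho_{f'}(x)\quad(x\in\wt N),\qquad
\tau^g(y^g)=\tau(y)^g\quad(g\in G).
\end{equation}
In the second formula, $g$ acts by the conjugation isomorphism $Q_\ell\to Q_{\ell^g}$. These formulas define an action of $\wt N\rtimes G$, and they agree on $N$. Hence they define an action of $\wt G$ on the cochains.

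\begin{definition}\label{d:admissible}
A cochain $\tau$ is {\it admissible} if $\wt G_\tau\wt N=\wt G$, and $\rho_f(\wt N_\tau)=Q_\chi$ for every flag $f=(B,\chi)$.
\end{definition}

Choose representatives $e_1,e_2,\ldots$ of the orbitals of $H$ contained in $\cE$. The list of these pairs, together with the partitions into color classes defined by $\sigma_{e_1},\sigma_{e_2},\ldots$, is called the {\it type} of $(G,N)$. We make these choices once for each reduced pair. For a fixed envelope, there are at most $2^{O(w^3\log^2n)}$ types, which is a small number.

\begin{lemma}\label{l:cochain}
Let $(G',N')$ be a reduced pair with the same envelope and the same type as $(G,N)$. Then $G'=\wt G_\tau$ for an admissible cochain $\tau$ of $(G,N)$.
\end{lemma}
\begin{proof}
Let $\sigma'_e$ be the colorings defined by $G'$. Name the colors so that $\sigma'_{e_j}=\sigma_{e_j}$ for all $j$. Each $e\in\cE$ has the form $e_j^h$ with $h\in H$. If $g\in G$ and $g'\in G'$ are preimages of $h$, then $\sigma'_e=\sigma_e^{g^{-1}g'}$, and $g^{-1}g'\in\wt N$. So the family $(\sigma'_e)_{e\in\cE}$ belongs to the $\wt G$-invariant set of all families of the form $(\sigma_e^{x_e})_{e\in\cE}$ with $x_e\in\wt N$.

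To such a family, we assign the cochain
$$
\tau(f,f')=\rho_f(x_e)^{-1}\rho_{f'}(x_e),
$$
where $e$ is the pair of blocks underlying the edge $(f,f')$. By Lemma~\ref{l:visible}, this assignment is well defined and injective. By~\eqref{e:action}, it commutes with the action of $\wt G$. Let $\tau$ correspond to $(\sigma'_e)_{e\in\cE}$. Lemma~\ref{l:few}, applied to $G'$, gives $G'=\wt G_\tau$. The cochain $\tau$ is admissible, because $G'\wt N=\wt G$ and $(N')^B=N^B$ for every block~$B$.
\end{proof}

\section{Counting admissible cochains}\label{s:count}

We keep the notation of Section~\ref{s:links}. The aim of this section is to prove the following statement.

\begin{proposition}\label{p:count}
The stabilizers $\wt G_\tau$ of the admissible cochains $\tau$ form a small number of $\wt N$-conjugacy classes.
\end{proposition}

A {\it level} is a $G$-invariant family $R=(R_\ell)$ of normal subgroups $R_\ell\trianglelefteq Q_\ell$. An {\it $R$-cochain} is a cochain whose values are taken modulo the groups $R_\ell$. The group $\wt G$ acts on the $R$-cochains, and we call an $R$-cochain admissible if it is the image of an admissible cochain. Its stabilizer then has both properties in Definition~\ref{d:admissible}. Let $\nu(R)$ be the number of $\wt N$-orbits of admissible $R$-cochains.

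\subsection{Long lines.}
A line is {\it long} if it contains more than $n^{4/5}$ flags, and {\it short} otherwise. There are at most $n^{1/5}$ long lines. For an $H$-invariant set $J$ of lines, put
$$
\wt N_J=\bigcap_{\ell\in J}\ \bigcap_{f\in\ell}\ker\rho_f,
$$
with $\wt N_\varnothing=\wt N$. This is a normal subgroup of $\wt G$.

\begin{lemma}\label{l:J}
There is a union $J$ of at most $\log w$ orbits of long lines such that $\wt N_J\le\ker\rho_f$ for every flag $f$ of every long line.
\end{lemma}
\begin{proof}
Start with $J=\varnothing$. If the condition fails at $f=(B,\chi)$, add the orbit of the line through $f$ to $J$. The $\chi$-isotypic component of $\mQ B$ is fixed pointwise by the new group $\wt N_J$, but not by the old one. So the orbits of $\wt N_J$ on $B$ become shorter. Since $\wt N_J$ is normal in the transitive group $\wt G$, their common length drops by a factor of at least~$2$.
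\end{proof}

Fix such a set $J$. Let $R^*$ be the level with $R^*_\ell=1$ if $\ell$ is short or $\ell\in J$, and $R^*_\ell=Q_\ell$ otherwise.

\begin{lemma}\label{l:long}
The admissible cochains with a given image $\tau^*$ at the level $R^*$ have at most $2^{O(n^{0.61})}$ distinct stabilizers.
\end{lemma}
\begin{proof}
Let $A=\wt G_{\tau^*}$ and $x\in A\cap\wt N$. By \eqref{e:action} and connectivity, the values $\rho_f(x)$ on a line of $J$ are conjugate to each other. Therefore
$$
z:=|A\cap\wt N:A\cap\wt N_J|\le\prod_{\ell\in J}|Q_\ell|\le(w!)^{n^{1/5}},
$$
and so $\log z\le n^{3/10}\log n$.

Let $\tau$ be admissible with image $\tau^*$. The group $\wt N_J$ does not change the values of a cochain on long lines. Hence $A\cap\wt N_J\le\wt G_\tau\le A$. Modulo $A\cap\wt N_J$, the group $\wt G_\tau$ is generated by at most $\log z$ elements of $A\cap\wt N$, together with preimages in $A$ of $d(H)$ fixed generators of $H$. This leaves at most $z^{\log z+d(H)}$ possibilities.
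\end{proof}

\subsection{Layers.}
It remains to show that $\nu(R^*)$ is small. For one line $\ell$ in each orbit, choose a series of characteristic subgroups of $Q_\ell$, and transport it by $G$ to the other lines of the orbit. We build the series from the bottom.

First ascend to $Z_\ell$ by steps of prime order. This is possible because $Z_\ell$ is cyclic by Lemma~\ref{l:rational}. After that, consider at each step the quotient of $Q_\ell$ by the last term. If its center is nontrivial, take the elements of order dividing $p$ in the center, for some prime $p$ dividing the order of the center. Otherwise take the socle. Thus, each factor of the series, called a {\it layer}, is of one of two kinds. It is either {\it central} and elementary abelian, or {\it noncentral}, by which we mean that none of its $Q_\ell$-chief factors is central.\medskip

For the level $R=(Q_\ell)$, we have $\nu(R)=1$. We descend from it to $R^*$ by steps $R\to R'$. In one step, we take an orbit $O$ of lines and replace $R_\ell$ by the next term $R'_\ell$ of the series for all $\ell\in O$. Put $U_\ell=R_\ell/R'_\ell$ for $\ell\in O$.

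To estimate $\nu(R')/\nu(R)$, fix an admissible $R$-cochain $\tau_0$, and put
$$
A=\wt G_{\tau_0},\qquad A_0=A\cap\wt N.
$$
It suffices to bound the number of $A_0$-orbits of admissible $R'$-cochains lying over~$\tau_0$.

\begin{lemma}\label{l:noncentral}
If the layers $U_\ell$ are noncentral, then $\nu(R')\le\nu(R)$.
\end{lemma}
\begin{proof}
Let $\tau_1$ and $\tau_2$ be admissible $R'$-cochains over $\tau_0$. We move $\tau_2$ to $\tau_1$ by elements of $A_0$, treating one edge at a time and, at each edge, one $Q_\ell$-chief factor of $U_\ell$ at a time, from the top down.

Let $A_1$ be the stabilizer in $A_0$ of the values on which $\tau_1$ and $\tau_2$ have already been made to agree. It contains $\wt N_{\tau_1}$ and $\wt N_{\tau_2}$. Let $y=(f,f')$ be the current edge. We work in the quotient $Q$ of $Q_\ell$ in which the current chief factor $V$ is a minimal normal subgroup. Then $s=\tau_1(y)$ and $t=\tau_2(y)$ satisfy $t\in Vs$. Consider the homomorphism
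$$
\phi:A_1\to Q\times Q,\qquad x\mapsto\bigl(\rho_f(x),\,s\rho_{f'}(x)s^{-1}\bigr).
$$
Since $\tau_1$ is admissible, $\phi(\wt N_{\tau_1})$ is the whole diagonal. Hence
$$
\phi(A_1)=\{(g,g'):\ g^{-1}g'\in S\}
$$
for some $S\trianglelefteq Q$. By~\eqref{e:action}, the $A_1$-orbit of the value $s$ at $y$ is $Ss$. The group $A_1$ preserves $Vs$, so $S=V$ or $S=1$.

If $S=V$, then an element of $A_1$ takes $t$ to $s$. Let $S=1$. Then for all $x\in\wt N_{\tau_2}$,
$$
s^{-1}\rho_f(x)s=\rho_{f'}(x)=t^{-1}\rho_f(x)t.
$$
Since $\tau_2$ is admissible, $\rho_f(x)$ runs over $Q$. Thus $ts^{-1}\in V\cap Z(Q)=1$, and $t=s$.
\end{proof}

\begin{lemma}\label{l:central}
Let the layers $U_\ell$ be central. Fix $\ell\in O$, and let $n_O$ be the total number of flags in the lines of $O$. Then
$$
\log\frac{\nu(R')}{\nu(R)}\le O\Bigl(\frac{n_O\log|U_\ell|}{\sqrt{\log n}}\Bigr)+\eta,
$$
where $\eta=0$ if $R'_\ell\ge Z_\ell$, and $\eta=\log|H^1(\ell,U_\ell)^{H_\ell}|$ otherwise.
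\end{lemma}
\begin{proof}
Let $\sC$ be the group of all functions that assign an element of $U_{\ell'}$ to each edge of each line $\ell'\in O$. Let $\sB\le\sC$ be the subgroup of coboundaries. The layers are central, so both groups are $H$-modules.

Fix an admissible $R'$-cochain $\tau_1$ over $\tau_0$. The $R'$-cochains over $\tau_0$ are the products $\tau_1c$ with $c\in\sC$. For $x\in A$ with image $h\in H$, we have $(\tau_1c)^x=\tau_1^xc^h$. In particular, $A_0$ acts on these cochains as the group of translations by some subgroup $\sT\le\sC$. This subgroup is $H$-invariant, because $A_0\trianglelefteq A$ and $A$ maps onto $H$.

The $A_0$-orbits therefore correspond to the elements of $\sC/\sT$. The stabilizer of an admissible cochain maps onto $H$, so the $A_0$-orbit of this cochain is $A$-invariant. Applying this to $\tau_1$ and $\tau_1c$, we see that
\begin{equation}\label{e:fixed}
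\tau_1c\ \text{is admissible}\quad\Longrightarrow\quad c\sT\in(\sC/\sT)^H.
\end{equation}

The {\it holonomy} of a cochain along a closed walk is the product of its values on the edges of the walk, with inverses taken for edges traversed backwards. An element of $\sC$ lies in $\sB$ if and only if all its holonomies are trivial. By~\eqref{e:action}, an element $x\in\wt N$ conjugates the holonomy along a walk based at $f$ by $\rho_f(x)$. Consequently, every holonomy of an admissible cochain on a line $\ell'$ lies in $Z_{\ell'}$.

This has two consequences. First, $\tau_1^x$ and $\tau_1$ have the same holonomies for all $x\in A_0$, so $\sT\le\sB$. Second, suppose that $R'_\ell\ge Z_\ell$. Then the admissible $R'$-cochains have trivial holonomies on the lines of $O$, so $c\in\sB$ in~\eqref{e:fixed}.

The number of orbits in question is thus at most $|(\sB/\sT)^H|$ if $R'_\ell\ge Z_\ell$. In general, it is at most $|(\sB/\sT)^H|\cdot|(\sC/\sB)^H|$. The module $\sC/\sB$ is induced from the $H_\ell$-module $H^1(\ell,U_\ell)$, which accounts for the term $\eta$.

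Finally, $\sB$ is a quotient of the direct sum of the layers taken over all $n_O$ flags in the lines of $O$. This is a direct sum of modules induced from subgroups of index at least $n^{9/10}$. By (G4), $\log|(\sB/\sT)^H|=O(n_O\log|U_\ell|/\sqrt{\log n})$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}.}
Add the estimates of Lemmas~\ref{l:noncentral} and~\ref{l:central} over all steps of the descent to $R^*$. The product of the orders of the central layers of $Q_\chi$ is at most $a(Q_\chi)$. By Lemma~\ref{l:rational}, the sum of the numbers $n_O\log|U_\ell|$ is at most
$$
\sum_{(B,\chi)}\log a(Q_\chi)=O\Bigl(\sum_{(B,\chi)}\dim\chi\Bigr)=O(n).
$$
So the first terms in Lemma~\ref{l:central} contribute $O(n/\sqrt{\log n})$.

A term $\eta$ occurs only for the layers inside $Z_\ell$. They have prime order, and $\log|Z_\ell|=O(\log n)$ by Lemma~\ref{l:rational}. Apply Lemma~\ref{l:graph} to the group $Y$ induced by $H_\ell$ on the flags of $\ell$ and on $U_\ell$ together. Here $r\le w+w^2\log n$.

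For a short line, $\log|Y|=O(n^{4/5}\log n)$. There are at most $w\le n^{1/10}$ orbits of such lines, so they contribute $O(n^{9/10}\log^3n)$. For a line of $J$, we have $\log|Y|\le\log|H|\le n^{0.97}$. There are at most $\log w$ orbits of such lines, so they contribute $O(n^{0.97}\log^3n)$.

Thus $\nu(R^*)$ is small, and the proposition follows from Lemma~\ref{l:long}.\qed

\section{Proof of Theorem~\ref{t:upper}}\label{s:upper}

Let $K\le\sym(\Omega)$ be transitive and $2$-closed, and let $(G,N)$ be the reduced pair given by Proposition~\ref{p:reduction}. Up to conjugacy, there is a small number of possibilities for $H=G^\Delta$. For each of them, the number of envelopes is small by Lemma~\ref{l:envelope}, and for each envelope the number of types is small.

Fix one reduced pair of each type that occurs. By Lemma~\ref{l:cochain}, every group of that type is the stabilizer of an admissible cochain of the fixed pair. By Proposition~\ref{p:count}, these stabilizers form a small number of conjugacy classes. Hence there is a small number of possibilities for $G$ up to conjugacy.

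Finally, either $K=G^{(2)}$, or the orbitals of $K$ are obtained by merging at most $n^{0.97}$ orbitals of $G$. The latter can be done in at most $2^{n^{0.97}\log n}$ ways. So $\sch(n)$ is small for all large $n$, and the remaining values of $n$ are absorbed by the constant~$c$.\qed

\section{Proof of Theorem~\ref{t:lower}}\label{s:lower}

We construct many twistings of one binary relational structure, all of which have transitive automorphism groups.\medskip

Fix an even integer $D\ge2$, and let $s\ge3$. Let $U=\mF_2^D$, with basis $u_1,\ldots,u_D$, and let $V$ be the direct sum of copies of $U$ indexed by $j\in\mZ_s$. We write $u^{(j)}$ for the copy of $u\in U$ in position $j$. Let $H$ be the semidirect product of $V$ with the group generated by the cyclic shift of positions.

Identify the group algebra $\Lambda=\mF_2V$ with the space of functions $V\to\mF_2$. It is generated by the elements $x_{j,i}=1+u_i^{(j)}$, which have zero squares, and the square-free monomials in them form a basis. For $a\subseteq\{1,\ldots,D\}$, put $x_{j,a}=\prod_{i\in a}x_{j,i}$. Let $\mathcal A$ be the set of all subsets $a$ of size $D/2+1$, and let $I$ be the ideal generated by the elements
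$$
q_a=\sum_{j\in\mZ_s}x_{j,a},\qquad a\in\mathcal A.
$$

\begin{lemma}\label{l:socle}
$\dim(\Lambda/I)^H\ge\binom{D}{D/2}^s/s$.
\end{lemma}
\begin{proof}
Consider the monomials $\mu=\prod_jx_{j,b_j}$ with $|b_j|=D/2$ for all $j$. They are linearly independent modulo $I$, because every monomial occurring in an element of $I$ has more than $D/2$ variables in some position.

If $i\in b_j$, then $x_{j,i}\mu=0$. Otherwise, put $a=b_j\cup\{i\}$. This set meets every $b_k$, so
$$
x_{j,i}\mu=q_a\prod_{k\ne j}x_{k,b_k}\in I.
$$
Thus $V$ fixes $\mu+I$. The sums of these monomials over the orbits of the cyclic shift give the required vectors.
\end{proof}

Put $\Delta=V\times\mZ_s$. The group $H$ acts regularly on $\Delta$, where $V$ acts by translations and the shift also adds $1$ to the second coordinate.

Let $W$ be the space of pairs $(\phi,\gamma)$, where $\gamma\in\mF_2$ and $\phi=(\phi_a)_{a\in\mathcal A}$ is a family of functions $U\to\mF_2$. Put
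$$
\lambda(\phi)=\sum_{a\in\mathcal A}\ \sum_{z\in\langle u_i:\ i\in a\rangle}\phi_a(z).
$$
For a function $t:\Delta\to\mF_2$, let $\cY_t$ be the structure on $\Omega=\Delta\times W$ with the following binary relations:
\begin{enumerate}
\item for each $\omega\in W$, the relation joining $(v,j,\omega')$ to $(v,j,\omega'+\omega)$;
\item for each nonzero $u\in U$, the relation joining $(v,j,\phi,\gamma)$ to $(v+u^{(j)},j,\phi',\gamma')$ whenever $\phi'(z)=\phi(z+u)$ for all $z\in U$;
\item the relation joining $(v,j,\phi,\gamma)$ to $(v,j+1,\phi',\gamma')$ whenever $\phi'(0)=\phi(0)$ and $\gamma'=\gamma+\lambda(\phi)+t(v,j)$.
\end{enumerate}
Isomorphisms between these structures are required to preserve each relation. Define $c(t)\in\Lambda$ by $c(t)(v)=\sum_jt(v,j)$.

\begin{lemma}\label{l:twist}
Suppose that $c(t)+I$ is fixed by $H$. Then $\aut(\cY_t)$ is transitive, and $\cY_t\cong\cY_{t'}$ if and only if $c(t)+I=c(t')+I$.
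\end{lemma}
\begin{proof}
By (1), an isomorphism permutes the copies of $W$ and maps each of them to its image by a translation. By (2) and (3), the permutation induced on $\Delta$ commutes with the maps $(v,j)\mapsto(v+u^{(j)},j)$ and $(v,j)\mapsto(v,j+1)$. These maps commute with $H$ and generate a transitive group, so the induced permutation lies in $H$. Moreover, an element $h\in H$, acting on the factor $\Delta$, takes $\cY_t$ to $\cY_{t^h}$, and $c(t^h)=c(t)^h$.

Now consider the permutation that adds $(\Phi(v,j),g(v,j))\in W$ on the copy of $W$ over $(v,j)$. It takes $\cY_t$ to $\cY_{t'}$ if and only if there are functions $f_a\in\Lambda$ such that
\begin{gather*}
\Phi(v,j)_a(z)=f_a(v+z^{(j)}),\\
g(v,j+1)+g(v,j)=\sum_{a}(x_{j,a}f_a)(v)+t(v,j)+t'(v,j).
\end{gather*}
For given functions $f_a$, a suitable $g$ exists if and only if $\sum_aq_af_a=c(t)+c(t')$. This proves the isomorphism criterion. It also shows that every element of $H$ lifts to an automorphism of $\cY_t$.

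Finally, let $(\phi,\gamma)\in W$. Put $f_a(v)=\phi_a(v_0+v_1)$, where $v_j\in U$ are the components of $v$. Then $x_{0,a}f_a=x_{1,a}f_a$, and $x_{j,a}f_a=0$ for all other $j$. Hence $q_af_a=0$. We may choose $g$ with $g(0,0)=\gamma$. This gives an automorphism that adds $(\phi,\gamma)$ on the copy of $W$ over $(0,0)$.
\end{proof}

By the two lemmas, at least $2^{\binom{D}{D/2}^s/s}$ pairwise non-isomorphic structures $\cY_t$ have transitive automorphism groups. These groups are $2$-closed of degree $n=s2^{Ds}|W|$.

The number of relations of $\cY_t$ and their valencies are bounded in terms of $D$. Each relation is determined by the group and the neighbors of one point. So one conjugacy class of groups arises from at most $n^{c_D}$ of our structures, where $c_D$ depends only on $D$. Thus
$$
\log\sch(n)\ge\frac1s\Bigl(\frac{2^D}{D+1}\Bigr)^s-c_D\log n.
$$
Choose $D$ so that $\log(D+1)<\varepsilon D$. Then the right-hand side exceeds $n^{1-\varepsilon}$ for all large~$s$.\qed

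\section{Non-schurian schemes and vertex-transitive graphs}\label{s:cor}

{\bf Proof of Corollary~\ref{c:schemes}.}
Let $\cX_0$ and $\cX_1$ be the two schemes of degree $d$. Name their basis relations so that the intersection numbers agree. For $d=16$, one can take the schemes of the $4\times4$ rook's graph and the Shrikhande graph.

Let $n=dm$ and $S\subseteq\mZ_m$. Take $m$ blocks of size $d$ indexed by $\mZ_m$. Place $\cX_1$ on the blocks with index in $S$, and $\cX_0$ on the others. For $i\ne j$, give all pairs leading from block $i$ to block $j$ a new color $j-i$. This well-known variant of the wreath product is a scheme.

An equivalence relation that is a union of basis relations either refines the partition into blocks or is refined by it. So an isomorphism between two of these schemes permutes the blocks, and it induces an affine map of $\mZ_m$ that takes one set $S$ to the other. Hence there are at least $2^m/m^2$ schemes of degree $n$ up to isomorphism. It remains to apply Theorem~\ref{t:upper}.\qed\medskip

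For the second corollary, we need two more known results.
\begin{enumerate}
\item[(G6)] Let a transitive group $K$ have more than $5n/6$ points in suborbits of length at most~$2$. Then all suborbits have length at most $2$, see~\cite{S}. In this case, $K$ has a normal subgroup that either contains $K_\alpha$ with index at most $2$, or is contained in $K_\alpha$ with index at most $2$, see~\cite{BL}.
\item[(G7)] Let $G$ be a group of order $n$ that is neither abelian of exponent greater than $2$ nor generalized dicyclic. Then a proportion $1-o(1)$ of the connection sets define Cayley graphs with automorphism group $G$, see~\cite{XZ}.
\end{enumerate}

{\bf Proof of Corollary~\ref{c:graphs}.}
We begin with lower bounds. The adjacency eigenvalues of a Cayley digraph of $\mZ_n$ with connection set $S$ are the sums $\sum_{s\in S}\zeta^s$ with $\zeta^n=1$. By Galois conjugation, $S$ is determined by these sums for one primitive root of unity of each order dividing $n$. So at most $n^{n^{o(1)}}$ sets $S$ give the same spectrum. Therefore, up to isomorphism, $\mZ_n$ has at least $2^{n-o(n)}$ Cayley digraphs and at least $2^{n/2-o(n)}$ Cayley graphs.

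Two Cayley graphs of $G$ with automorphism group $G$ are isomorphic only if their connection sets are equivalent under $\aut(G)$, and $|\aut(G)|\le n^{\log n}$. Apply (G7) to dihedral groups and to elementary abelian $2$-groups. This gives at least $2^{3n/4-o(n)}$ Cayley graphs if $n$ is even, and at least $2^{n-o(n)}$ if $n$ is a power of~$2$.\medskip

Now let $K$ be the automorphism group of a vertex-transitive graph or digraph. By Theorem~\ref{t:upper}, there are $2^{o(n)}$ possibilities for $K$ up to conjugacy. Suppose that $K$ is not regular. The number $k$ of fixed points of $K_\alpha$ is a proper divisor of $n$, and $K$ has at most $(n+k)/2\le3n/4$ orbitals. Every $K$-invariant digraph is a union of orbitals, so the statement on digraphs follows.

Let $r$ be the number of orbits of $K$ on unordered pairs of distinct points. Then $K$ preserves exactly $2^r$ graphs. If $n$ is a power of $2$, the bound $r\le3n/4$ suffices.

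Let $n$ be even and not a power of $2$. If $k\le n/3$, then $r\le2n/3$. If $k=n/2$, then the orbitals of valency $1$ form a group of order $n/2$, in which inversion is transposition. This group is not an elementary abelian $2$-group, so at most three quarters of its elements have trivial square. Hence $r\le7n/16+n/4=11n/16$. In both cases, $r\le3n/4-n/16$.

Finally, let $n$ be odd, and suppose that $K$ has no regular subgroup. If the hypothesis of (G6) held, then we would have $|K_\alpha|\le2$, because a normal subgroup of $K$ cannot have orbits of length $2$. Then $K$ would have a normal $2$-complement, which is regular. So at most $5n/6$ points lie in suborbits of length at most $2$. Each orbit on unordered pairs is a regular graph of even valency. Therefore
$$
r\le\frac12\cdot\frac{5n}6+\frac14\cdot\frac n6=\frac n2-\frac n{24}.
$$
Comparing these estimates with the lower bounds above completes the proof.\qed\medskip

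We close with two questions. The first is to find the true maximal order of $\log\sch(n)$, which lies between $n^{1-o(1)}$ and $O(n/\sqrt{\log n})$. The second is whether the number of separable schemes of degree $n$ is also $2^{o(n)}$. Our proof does not apply to them, because a separable scheme need not be schurian~\cite{R}.

\end{document}
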